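# Every constant-factor sketch of high-dimensional Earth Mover's Distance has polynomial size

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that, for every constant $c$, approximating the Earth Mover's Distance between two $n$-point multisets in $\{0,1\}^{O(\log n)}$ within a factor $c$ requires $\Omega_c(n^{1/200})$ bits of one-way communication. The exponent does not depend on $c$. The bound applies to arbitrary nonlinear sketches and to one-pass insertion-only streams. The best previous bound for arbitrary constant $c$ was $\Omega(\log n)$.

We also prove $n^{\Omega(1/c^p)}$ lower bounds in $\ell_p$ for growing $c$. These hold for Earth Mover's Distance and, in one-pass dynamic streams, for minimum spanning tree and facility location. The method extends the spike-in-noise argument of Andoni, Nguyen, Polyanskiy and Wu from linear measurements to arbitrary messages.

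## 1. Introduction

Fix $p\in[1,\infty)$ and give $\{0,1\}^d$ the $\ell_p$ metric. For multisets $A,B$ of equal size, $\mathrm{EMD}(A,B)$ is the minimum cost of a perfect matching between them. MST is the cost of a minimum spanning tree. The uniform facility location cost (UFL) is the minimum, over sets of facilities in $\mathbb R^d$, of a given opening cost per facility plus the sum of the distances from the input points to their nearest facilities.

A *$c$-approximation* outputs a number between the true value and $c$ times that value, with probability at least $2/3$. In a *one-way protocol* for EMD, Alice holds $A$ and sends one message to Bob, who holds $B$. Randomness is public and free. A sketch or one-pass streaming algorithm using $s$ bits gives a protocol using $s$ bits.

### Previous results

Can these costs be approximated within a constant factor, in high dimension, in one pass and polylogarithmic space? The question goes back to Indyk's geometric streaming model [10], and Czumaj et al. [7] call it a major open problem.

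- **EMD.** Andoni, Indyk and Krauthgamer [2] proved a communication lower bound of $\Omega(d/c)$ on the Hamming cube. Padaki, Singal and Waingarten [15] record this as the state of the art in September 2026. Polylogarithmic space gives approximation $O(\log n\log d)$ in one pass [2] and $\tilde O(\log n)$ in two [6]. On the planar grid $[\Delta]^2$, space $\Delta^\epsilon$ gives approximation $O(1/\epsilon)$ [1].
- **MST.** For large $c$, the known lower bound is about $(\log n)/c$ in $\ell_1$ [6]. In $\ell_2$, factors below $1.1035$ require $\Omega(\sqrt n)$ space, while $n^{O(\epsilon)}$ space gives approximation $\tilde O(\epsilon^{-2})$ [5].
- **UFL.** In $\ell_2$, factors below $1.085$ require $\Omega(\sqrt n)$ space, while $\tilde O(n^\epsilon)$ space gives approximation $O(1/\epsilon)$. With two passes, polylogarithmic space gives a constant factor [7].

Polynomial lower bounds for all constant factors were recently obtained for a different problem, the diameter in dynamic streams [15, 8].

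### New results

Throughout, $d$ is even and sufficiently large, $n=4^d$, and $\log$ has base 2.

**Theorem 1.** For all fixed $c\ge1$ and $p\in[1,\infty)$, every one-way protocol that $c$-approximates EMD between $n$-point multisets in $(\{0,1\}^d,\ell_p)$ uses
$$\Omega_{c,p}(2^{d/100})=\Omega_{c,p}(n^{1/200})$$
bits.

Thus no constant approximation, however large, is possible in space $n^\epsilon$ for $\epsilon<1/200$. This separates high-dimensional EMD from Euclidean MST, Euclidean UFL and planar EMD.

**Theorem 2.** For each $p\in[1,\infty)$ there is $\delta_p>0$ such that, whenever $1\le c^p\le\delta_p\,d/\log d$, each of the following requires at least $2^{\delta_pd/c^p}$ bits on $(\{0,1\}^d,\ell_p)$:

1. a one-way protocol that $c$-approximates EMD between $n$-point multisets;
2. a one-pass algorithm that $c$-approximates MST, or UFL, on streams of at most $n$ insertions followed by deletions of previously inserted points.

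Consequently, $\mathrm{poly}(d)$ space forces $c=\Omega((d/\log d)^{1/p})$ for all three problems. This answers the question above negatively for dynamic streams. For UFL it also separates one pass from two exponentially.

For EMD on the cube, this bound on $c$ is optimal up to a factor $O((\log d)^{1/p})$. Indeed, $\frac12\|1_A-1_B\|_1$ is within a factor $d^{1/p}$ of EMD and can be sketched in $\mathrm{poly}(d)$ bits [11].

Section 5 extends the results to distinct points and to real-valued linear sketches.

### The idea

Andoni, Nguyen, Polyanskiy and Wu [3] prove their lower bound for frequency moments by hiding a randomly placed spike in Gaussian noise. A sketch with $s$ orthonormal rows has squared column norms summing to $s$, so its total sensitivity to spikes is limited. A second-moment calculation over the spike's position then shows that the spike is invisible.

We use this strategy to hide the *correlation between two spikes*. The noise consists of further spikes. The column norms are replaced by Hellinger sensitivities, which obey a similar budget for any $s$-bit message (Lemma 3). A second-moment calculation then shows that the message cannot detect an interaction between two weakly correlated spikes (Lemma 4). Finally, we construct cheap and expensive instances that differ only through such interactions.

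## 2. Hiding correlations from an arbitrary message

Let $\Gamma$ be a finite abelian group and let $w$ be uniform in $\Gamma$. Norms and means of functions on $\Gamma$ refer to the uniform probability measure. Put
$$T_yf(w)=f(w+y),\qquad D_y=T_y-I.$$
For a random element $\xi$, put $P_\xi=\mathbb E\,T_\xi$ and $L_\xi=\mathbb E\,D_\xi$. All these operators commute, and $P_\xi$ is a contraction on $L^1$.

For $0<\eta\le1$, call a pair $(\xi,\zeta)$ *$\eta$-correlated* if, for all real functions $u,v$,
$$|\mathbb E\,u(\xi)v(\zeta)-\mathbb E\,u(\xi)\,\mathbb E\,v(\zeta)|\le\eta\sqrt{\mathbb E\,u(\xi)^2\;\mathbb E\,v(\zeta)^2}.\tag{1}$$
Independent pairs satisfy (1). The property is preserved by applying a function to each member of the pair.

Fix integers $\lambda,s\ge1$ and set $b=(s+1)/\lambda$. A *dose* of $\xi$ is a sum of $N+N'$ independent copies of $\xi$. Here $N$ is Poisson with mean $\lambda$, and $N'$ is independent and uniform on $\{0,\dots,\lambda-1\}$. We say that $Z$ *contains* certain doses if it is the sum of those doses and a remainder, all independent.

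**Lemma 3 (sensitivity budget).** Suppose $Z$ contains a dose of $\xi$. Let $g:\Gamma\to[-1,1]$ and $f:\Gamma\to[2^{-s},2]$. Put $G=P_Zg$, $F=P_Zf$ and $\varphi=\sqrt F$. Then:

- (a) $\mathbb E_\xi(D_\xi G(w))^2\le b$ for every $w$.
- (b) $\mathbb E_\xi(D_\xi\varphi(w))^2\le b\,\varphi(w)^2$ for every $w$.
- (c) $\|L_\xi\varphi\|_2^2\le b^{3/2}\,\mathbb Ef$.

*Proof.* For $y$ in the support of $\xi$, let $N_y$ count the occurrences of $y$ in the Poisson part of the dose. These counts are independent Poisson variables with means $t_y=\lambda\Pr(\xi=y)$. For every function $u$,
$$\mathbb E[N_y\,u(Z)]=t_y\,\mathbb E\,u(Z+y).\tag{2}$$

(a) The variables $(N_y-t_y)/\sqrt{t_y}$ are orthonormal. By (2), their inner products with $g(w+Z)$ are $\sqrt{t_y}\,D_yG(w)$. Bessel's inequality gives $\sum_yt_y(D_yG(w))^2\le1$.

(b) Fix $w$. Put $x_y=F(w+y)/F(w)$ and
$$U=\sum_y\big(N_y\ln x_y-t_y(x_y-1)\big),$$
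so that $\mathbb Ee^U=1$. Let $\mathbb E'$ denote expectation after reweighting by the density $f(w+Z)/F(w)$, which is at most $2^{s+1}$. By (2) and Jensen's inequality,
$$\sum_yt_y(x_y\ln x_y-x_y+1)=\mathbb E'U\le\ln\mathbb E'e^U\le s+1.$$
Now use $x\ln x-x+1\ge(\sqrt x-1)^2$.

(c) The operator $P_Z$ has the factor $\lambda^{-1}\sum_{j<\lambda}P_\xi^j$. Multiplying this factor by $L_\xi$ gives $(P_\xi^\lambda-I)/\lambda$. Hence $\|L_\xi F\|_1\le(2/\lambda)\mathbb Ef\le b\,\mathbb Ef$.

The identity $2\varphi D_y\varphi=D_yF-(D_y\varphi)^2$ and part (b) give $2\varphi|L_\xi\varphi|\le|L_\xi F|+bF$. Therefore $\mathbb E[\varphi|L_\xi\varphi|]\le b\,\mathbb Ef$. Part (b) also gives $|L_\xi\varphi|\le\sqrt b\,\varphi$ pointwise, and (c) follows. ∎

The next lemma gains a small factor $\theta$ over the natural second-order scale $b$.

**Lemma 4 (decoupling).** Let $(\xi,\zeta,Y)$ have any joint distribution in which $(\xi,\zeta)$ is $\eta$-correlated. Suppose $Z$ contains doses of $\xi,\zeta,\zeta,Y$, and $b\le1$. Put $\theta=\sqrt\eta+b^{1/4}$. Then every $f:\Gamma\to[2^{-s},2]$ satisfies
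$$\big\|\mathbb E[T_YD_\xi D_\zeta]\,P_Zf\big\|_1\le32\,\theta b\;\mathbb Ef.$$

*Proof.* Write $Z=Z_1+Z_2$ with independent summands, where $Z_1$ contains doses of $\xi,\zeta$ and $Z_2$ contains doses of $\zeta,Y$. Put $F=P_{Z_1}f$ and $\varphi=\sqrt F$. By duality, it suffices to bound
$$\mathbb E\big[G(w-Y)\,D_\xi D_\zeta F(w)\big],\qquad G=P_{-Z_2}g,\tag{3}$$
for every $g$ with $|g|\le1$.

Lemma 3(b,c) applies to $\varphi$ for both $\xi$ and $\zeta$. These conclusions are homogeneous in $f$, so we may rescale to $\mathbb Ef=\mathbb E\varphi^2=1$. Lemma 3(a) applies to $G$ for $-\zeta$ and $-Y$.

Let $\|\cdot\|$ be the $L^2$ norm over $w$ and the independent triple $(\xi,\zeta,Y)$. Evaluating all functions at $w$, write
$$\alpha=D_\xi\varphi,\quad\beta=D_\zeta\varphi,\quad\kappa=D_\xi D_\zeta\varphi,\quad\rho=D_{-Y}G.$$
Then $\|\alpha\|,\|\beta\|,\|\varphi\rho\|\le\sqrt b$ and $|\rho|\le2$. Translation invariance gives $\|\kappa\|\le2\sqrt b$.

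*Step 1: a better bound on $\kappa$.* For a character $\chi$ of $\Gamma$, let $e_\xi(\chi)=\mathbb E|\chi(\xi)-1|^2$. We have
$$e_\xi\le2|\mathbb E\chi(\xi)-1|,\qquad\mathbb E|\chi(\xi)-1|^4\le4e_\xi,$$
and likewise for $\zeta$. Parseval's identity, (1) and Cauchy–Schwarz give
$$\begin{aligned}\|\kappa\|^2&=\sum_\chi|\hat\varphi(\chi)|^2\,\mathbb E\big[|\chi(\xi)-1|^2|\chi(\zeta)-1|^2\big]\\&\le\sum_\chi|\hat\varphi(\chi)|^2\big(e_\xi e_\zeta+4\eta\sqrt{e_\xi e_\zeta}\big)\\&\le4\|L_\xi\varphi\|\,\|L_\zeta\varphi\|+4\eta\|\alpha\|\,\|\beta\|\le4b^{3/2}+4\eta b.\end{aligned}$$
Thus $\|\kappa\|\le2\theta\sqrt b$.

*Step 2: expansion.* Expanding squares gives
$$D_\xi D_\zeta F=2\varphi\kappa+2\alpha\beta+\kappa(2\alpha+2\beta+\kappa).$$
Since $G(w-Y)=G+\rho$, the quantity (3) is the sum of the expectations of the following five terms.

(i) The term $\kappa(2\alpha+2\beta+\kappa)G(w-Y)$ contributes at most $6\sqrt b\,\|\kappa\|\le12\theta b$ in absolute value.

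(ii) The term $2\varphi\kappa\rho$ contributes at most $2\|\kappa\|\,\|\varphi\rho\|\le4\theta b$.

(iii) For the term $2\varphi G\kappa$, put $\psi=\varphi G$. Translating $w$ gives $\mathbb E[\psi\kappa]=\mathbb E[\alpha D_{-\zeta}\psi]$. Also,
$$\|D_{-\zeta}\psi\|\le\|D_{-\zeta}\varphi\|+\|\varphi D_{-\zeta}G\|\le2\sqrt b.$$
Applying (1) for each fixed $w$ bounds the contribution by
$$2\big(\|L_\xi\varphi\|+\eta\|\alpha\|\big)\|D_{-\zeta}\psi\|\le4\theta b.$$

(iv) Applying (1) for each fixed $w$, the term $2\alpha\beta G$ contributes at most $2(b^{3/2}+\eta b)\le2\theta b$.

(v) For the term $2\alpha\beta\rho$, fix $w$. Write $\alpha=\alpha_1+\alpha_2$, where $\alpha_1=\alpha\,1_{|\alpha|\le\varphi}$, and split $\beta$ in the same way. Lemma 3(b) gives $\mathbb E|\alpha_2|\le b\varphi$ and $\mathbb E\alpha_1^4\le b\varphi^4$, and likewise for $\beta$. By (1),
$$\mathbb E|\alpha_2\beta|,\ \mathbb E|\alpha_1\beta_2|\le(b^{3/2}+\eta b)\varphi^2,\qquad\mathbb E\,\alpha_1^2\beta_1^2\le(b^2+\eta b)\varphi^4.$$
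Using $|\rho|\le2$ and $\mathbb E\rho^2\le b$, we obtain
$$\mathbb E|\alpha\beta\rho|\le\Big(4(b^{3/2}+\eta b)+\sqrt{b(b^2+\eta b)}\Big)\varphi^2\le5\theta b\,\varphi^2.$$
After averaging over $w$, this term contributes at most $10\theta b$.

The five bounds sum to $32\theta b$. ∎

Now let $V$ be a finite set, and write $|x|_1=\sum_a|x(a)|$ for $x\in\mathbb Z^V$. Call two bounded random vectors $X^0,X^1\in\mathbb Z^V$ *$(K,h,\eta)$-equivalent* if
$$\mathbb E\,T_{X^0}-\mathbb E\,T_{X^1}=\sum_{i=1}^K\pm\,\mathbb E[T_{Y_i}D_{\xi_i}D_{\zeta_i}]\tag{4}$$
as operators on functions on $\mathbb Z^V$, where each $(\xi_i,\zeta_i)$ is $\eta$-correlated and $|\xi_i|_1,|\zeta_i|_1,|Y_i|_1\le h$.

Given (4), set
$$\lambda=\lceil1/\eta\rceil,\qquad m=600Kh\lambda.$$
Let $Z$ be the sum, over all $i$, of independent doses of $\xi_i,\zeta_i,\zeta_i,Y_i$. Then
$$\mathbb E|Z|_1\le6Kh\lambda=m/100.\tag{5}$$
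For $j\in\{0,1\}$, let $S^j$ be $Z$ plus $m$ independent copies of $X^j$.

**Proposition 5.** Let $q\ge2$, let $w$ be uniform in $\mathbb Z_q^V$ and independent of $S^0,S^1$, and let $M:\mathbb Z_q^V\to\{0,1\}^s$ be any function. Suppose the laws of $(w,M(w+S^0))$ and $(w,M(w+S^1))$ have total variation distance at least $1/4$. Then
$$s+1\ge\frac{\eta^{-1/5}}{2\cdot10^5\,K^2h}.$$

*Proof.* If $b>1$, then $s+1>1/\eta$ and we are done. Assume $b\le1$, and reduce all vectors modulo $q$.

For each message $\mu$, put $f_\mu=1_{M=\mu}+2^{-s}$. Then $\sum_\mu\mathbb Ef_\mu=2$. Since $P_{S^0}-P_{S^1}$ annihilates constants, the total variation distance equals
$$\tfrac12\sum_\mu\|(P_{S^0}-P_{S^1})f_\mu\|_1.$$
We have the telescoping identity
$$P_{S^0}-P_{S^1}=\sum_{j=0}^{m-1}P_{X^0}^jP_{X^1}^{m-1-j}(P_{X^0}-P_{X^1})P_Z.$$
By (4) and Lemma 4, the distance is at most $32mK\theta b$. Since $\theta\le2((s+1)\eta)^{1/4}$,
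$$\tfrac14\le38400\,K^2h\,(s+1)^{5/4}\eta^{1/4}.$$
Rearranging proves the claim. ∎

## 3. Equivalent configurations with different geometry

### 3.1 A quotient of the cube

As in Khot and Naor [13] and in [2], we work with cosets of a code. Choose a subspace $C\subset\mathbb F_2^d$ of dimension $d/2$ such that every nonzero word of $C$ and of $C^\perp$ has weight greater than $d/20$. A random subspace works: a Hamming ball of radius $d/20$ has at most $2^{0.3d}$ points, so the failure probability is at most $2\cdot2^{-d/5}$.

Let $V=\mathbb F_2^d/C$, and call its elements *sites*. Let $\operatorname{dist}(a,a')$ be the least Hamming distance between the two cosets. For uniform $a$ and any fixed $a'$,
$$\Pr[\operatorname{dist}(a,a')\le d/20]\le2^{-d/5}.\tag{6}$$

Fix an even integer $k\ge12$. A *step* is a random vector in $\mathbb F_2^d$ whose bits are independently $1$ with probability $1/k$. If $a$ is a uniform site and $\gamma$ is an independent sum of $j$ independent steps, then
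$$(a,a+\gamma)\text{ is }2^{-jd/(10k)}\text{-correlated}.\tag{7}$$
Indeed, the characters of $V$ are indexed by $z\in C^\perp$. Adding $\gamma$ has eigenvalues $(1-2/k)^{j|z|}$, which are at most $e^{-jd/(10k)}$ for $z\ne0$.

A *configuration* of size $h$ consists of fixed signs $\sigma_1,\dots,\sigma_h$ and random sites $a_1,\dots,a_h$, each marginally uniform. Its vector is $X=\sum_i\sigma_i\mathbf e_{a_i}\in\mathbb Z^V$. For EMD we need two properties.

- **Near.** All but at most $h/k$ indices can be grouped into fixed pairs $\{i,j\}$ with $\sigma_i=-\sigma_j$ and $\mathbb E\operatorname{dist}(a_i,a_j)\le2d/k$.
- **Far.** There is a fixed partition $I_+\cup I_-$ of the indices in which at most $h/k$ indices have a sign different from that of their part. Moreover, $a_i$ and $a_j$ are independent whenever $i\in I_+$ and $j\in I_-$.

### 3.2 Clusters

**Lemma 6.** Fix any $k$ signs. Let $X^0$ have sites $a_i=o+\gamma_i$, where $o$ is uniform and the $\gamma_i$ are independent steps. Let $X^1$ have independent uniform sites. Then $X^0,X^1$ are $(2k-2,\,k,\,2^{-d/(10k)})$-equivalent.

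If the signs alternate, $X^0$ is Near and $X^1$ is Far. If all signs are positive, all vectors in (4) are nonnegative.

*Proof.* Replace $a_k,a_{k-1},\dots,a_2$ by independent uniform sites, one at a time. When replacing $a_j$, put
$$\xi=\sigma_j\mathbf e_{a_j},\qquad\zeta=\sum_{i<j}\sigma_i\mathbf e_{a_i}.$$
Let $\xi'$ be the replacement for $\xi$, and let $Y$ be the sum of the terms already replaced.

Given $o$, the vectors $\xi$ and $\zeta$ are independent. So (7), applied after taking the conditional expectation of $v(\zeta)$ given $o$, shows that $(\xi,\zeta)$ is $2^{-d/(10k)}$-correlated. The pair $(\xi',\zeta)$ is independent.

Now use $T_{\xi+\zeta}=D_\xi D_\zeta+T_\xi+T_\zeta-I$. Since $(Y,\xi)$ and $(Y,\xi')$ have the same law,
$$\mathbb E\,T_{Y+\xi+\zeta}-\mathbb E\,T_{Y+\xi'+\zeta}=\mathbb E[T_YD_\xi D_\zeta]-\mathbb E[T_YD_{\xi'}D_\zeta].$$
Summing over $j$ gives (4). The remaining assertions are immediate. ∎

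### 3.3 Making the exponent independent of $k$

In Lemma 6, the configurations already differ on sites two steps apart. We now make them agree exactly on all sets of diameter at most $k$ steps.

A *signed graph* is a finite simple graph with a sign $\sigma_v$ on each vertex.

**Lemma 7.** There are signed graphs $H^0,H^1$, with the same number $h\ge k$ of vertices and depending only on $k$, with the following properties.

1. Both have girth greater than $4k$, and they have the same multiset of rooted signed balls of radius $k$, up to isomorphism.
2. $H^0$ has a matching between opposite signs that covers all but $h/k$ vertices.
3. $H^1$ splits into parts $I_+,I_-$ with no edges between them, and at most $h/k$ vertices have a sign different from that of their part.
4. Each graph has a map $v\mapsto z(v)$ into some Hamming cube such that adjacent vertices differ in exactly one coordinate. Distinct edges in a ball of radius $k$ use distinct coordinates. Vertices in the same component at graph distance greater than $k$ differ in more than $k$ coordinates.

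The first stage of the proof is a signed version of the degree padding of Kapralov, Mitrović, Norouzi-Fard and Tardos [12]. The second uses mod-2 homology covers, as in [4, 14].

*Proof.* Define *types* by $\tau_0(v)=\sigma_v$ and
$$\tau_{j+1}(v)=\big(\tau_j(v),\ \text{the multiset }\{\tau_j(u):u\sim v\}\big).$$
Two graphs *agree to depth $j$* if their multisets of $\tau_j$-types are equal.

*Stage 1: agreement to depth $k$.* Take $t\ge k^2$. Initially, let $H^0$ consist of a $K_{t,t}$ with oppositely signed sides, together with $t^2$ disjoint edges joining opposite signs. Let $H^1$ consist of $t$ stars with a negative center and $t$ positive leaves, together with $t$ stars with the signs reversed.

These graphs agree to depth 1. The first has a perfect matching. In the second, put each star in the part named by its leaves. The fraction of wrongly signed vertices is $1/(t+1)$.

Suppose the current graphs agree to depth $j\ge1$, and let $\Delta$ bound their degrees. Choose a new $t\ge2\Delta k^2$ and do the following to each graph.

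- Take $t$ disjoint copies.
- For each original vertex $v$, add new signed vertices, called *hubs of $v$*, each adjacent to all $t$ copies of $v$. Add just enough that each copy has exactly $\Delta$ neighbors of each sign.

We claim that, for all $i\ge0$, the new $\tau_{i+1}$-type of a copy of $v$ is determined by the old $\tau_i(v)$. Likewise, the new $\tau_{i+1}$-type of a hub of $v$ is determined by its sign and the old $\tau_i(v)$. The rules are the same in both graphs.

For $i=0$ this holds by construction. For $i\ge1$, the old $\tau_i(v)$ determines the old $\tau_{i-1}$-types of $v$ and its neighbors, and the number of hubs of each sign. By induction, these data determine the new $\tau_i$-types of the copy or hub and of all its neighbors. This proves the claim.

Since $j\ge1$, the old $\tau_j(v)$ determines the numbers of hubs of $v$. Hence the new graphs agree to depth $j+1$.

Copy the matching and the partition, leaving hubs unmatched and placing each hub in the part of its vertex. Each exceptional fraction grows by at most $2\Delta/t\le1/k^2$. After $k-1$ rounds, the graphs agree to depth $k$ and satisfy properties 2 and 3.

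*Stage 2: covers.* For a graph $H$ with edge set $E$, define $\widehat H$ on $V(H)\times\mathbb F_2^E$ by joining $(u,z)$ to $(v,z+1_e)$ for each edge $e=uv$. Signs, types, matchings and partitions lift to $\widehat H$. Our two graphs have equally many edges, so passing to these covers preserves agreement to depth $k$ and properties 2 and 3.

A cycle in $\widehat H$ projects to a closed nonbacktracking walk that uses each edge an even number of times. The edges used contain a cycle, so the girth at least doubles. Take covers until both girths exceed $4k$, and then take one more. These last covers are $H^0,H^1$.

When a ball of radius $k$ is a tree, it is determined by the $\tau_k$-type of its root. To see this, consider the depth-$j$ branch at $u$ directed away from a neighbor $v$, for $j\ge1$. It is determined by $\tau_j(u)$ and $\tau_{j-1}(v)$: remove one occurrence of $\tau_{j-1}(v)$ from the neighbor types of $u$, and recurse. This proves property 1.

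For property 4, use the coordinate $z$ of the last cover. A ball of radius $k$ projects injectively to the base graph, so its edges use distinct coordinates.

Finally, suppose $(v,z)$ and $(v',z')$ are connected and $z+z'$ has weight at most $k$. View $z+z'$ as a set of edges in the base graph. By the girth bound it is a forest. Its odd-degree vertices are exactly $v,v'$, or there are none if $v=v'$. It is therefore a possibly empty path from $v$ to $v'$. Its lift joins $(v,z)$ to $(v',z')$ in at most $k$ edges. ∎

**Lemma 8.** There are a Near configuration $X^0$ and a Far configuration $X^1$ of size $h\ge k$ that are $(K,h,2^{-d/20})$-equivalent, where $K$ and $h$ depend only on $k$.

*Proof.* Do the following for each graph of Lemma 7. Choose an independent step $\gamma_e$ for every coordinate $e$ of $z$, and an independent uniform site $o_Q$ for every component $Q$. Give each $v\in Q$ the site
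$$a_v=o_Q+\sum_ez_e(v)\gamma_e.$$
Adjacent sites differ by one step, and sites in different components are independent. So properties 2 and 3 give Near and Far.

By property 4 and (7), the pair $(a_u,a_v)$ is $2^{-d/20}$-correlated whenever the graph distance between $u$ and $v$ exceeds $k$. This includes infinite distance.

Put $x_v=\sigma_v\mathbf e_{a_v}$ and $D_U=\prod_{v\in U}D_{x_v}$. Then $T_X=\sum_UD_U$, summed over all vertex subsets. Call a nonempty set $U$ *local* if its graph diameter is at most $k$. The local sets contribute
$$\sum_v\ \sum_{\text{local }U\ni v}\frac{\mathbb E\,D_U}{|U|}$$
to $\mathbb E\,T_X$.

The ball of radius $k$ around $v$ is an isometric subtree. On this ball, $a_v$ is uniform and the edge increments are independent steps, independent of $a_v$. Thus the inner sum depends only on the isomorphism class of the rooted signed ball. By property 1, the local contributions of the two graphs cancel. So do the contributions of $U=\emptyset$.

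Every other $U$ contains vertices $u,v$ at distance greater than $k$. Expanding the other factors gives
$$D_U=\sum_{U'\subseteq U\setminus\{u,v\}}\pm\,T_{\sum_{i\in U'}x_i}\,D_{x_u}D_{x_v}.$$
Taking expectations gives (4) with $K\le2\cdot4^h$. ∎

## 4. Proofs of the theorems

Let $k$ be the least even integer greater than $(32000c)^p$, and put $\epsilon=k^{-1/p}$. Choose $X^0,X^1$ as follows.

| Result | Configurations |
|---|---|
| Theorem 1 | Lemma 8 |
| Theorem 2, EMD | Lemma 6, alternating signs |
| Theorem 2, MST and UFL | Lemma 6, positive signs |

For Theorem 2, take $\delta_p$ small enough that $k\le d/(400\log d)$. In every case, for large $d$ we have $K,h\le2d$, $h\ge k$ and $\eta\ge2^{-d/20}$. With $m,Z,S^0,S^1$ as in Section 2, it follows that $mh\le2^{d/15}$.

Call the $mh$ sites in the $m$ copies of the configuration *principal*. Put
$$W=mh|C|\,d^{1/p},\qquad r=(d/20)^{1/p}\ge d^{1/p}/20.$$

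### 4.1 The inputs

Set $q=2^d$. Bob receives a uniform $w\in\{0,\dots,q-1\}^V$. Alice receives $u=w+S\bmod q$, where $S$ is $S^0$ or $S^1$. The probability that any coordinate wraps around is at most $\mathbb E|S|_1/q=o(1)$. Otherwise $u-w=S$ over the integers.

**EMD.** Alice's multiset $A$ contains each $x\in\{0,1\}^d$ with multiplicity $u(x+C)$. She pads it to size $n=4^d$ with copies of the origin. Bob forms $B$ from $w$ in the same way.

Write $\|\cdot\|_{\rm tr}$ for the transportation norm on zero-sum vectors, so that $\mathrm{EMD}(A,B)=\|1_A-1_B\|_{\rm tr}$. For a site $a$, let $\nu_a=1_a-|C|\,1_{\{0\}}$, where $1_a$ is the indicator of the coset. Without wraparound,
$$\mathrm{EMD}(A,B)=\Big\|\sum_aS(a)\nu_a\Big\|_{\rm tr}.$$

**MST and UFL.** Here $S\ge0$. Alice inserts $u(x+C)$ copies of each $x$ and sends the memory state. Bob deletes $w(x+C)$ copies of each $x$. Without wraparound, the stream is legal and leaves $S(x+C)$ copies of $x$. On illegal streams Bob's answer may be arbitrary. The opening cost for UFL is $r$.

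For each problem, let $\operatorname{cost}(S)$ be the resulting value in the absence of wraparound.

### 4.2 The cost of $S^0$ is small

We show that
$$\mathbb E\operatorname{cost}(S^0)\le4\epsilon W.\tag{8}$$

Translation by a shortest vector matches the cosets $a,a'$ at cost $|C|\operatorname{dist}(a,a')^{1/p}$. If $\mathbb E\operatorname{dist}(a,a')\le2d/k$, Jensen's inequality bounds the expected cost by $2\epsilon|C|d^{1/p}$.

For EMD, the paired sites therefore contribute at most $\epsilon W$ in expectation. Since $\|\nu_a\|_{\rm tr}\le|C|d^{1/p}$, the unpaired sites contribute at most $W/k$. By (5), the noise contributes at most $W/(100h)$. The triangle inequality gives (8).

For MST and UFL, connect the points of $a_2,\dots,a_k$ to their translates in $a_1$, in every cluster. The expected total cost is at most $2\epsilon W$. There remain $(m+|Z|_1)|C|$ points, namely those of the first cosets and the noise. Join them by a tree, or open a facility at each. This costs at most $d^{1/p}$ per point, hence at most $2W/k$ in expectation. This proves (8).

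By Markov's inequality,
$$\Pr[\operatorname{cost}(S^0)\le400\epsilon W]\ge0.99.\tag{9}$$

### 4.3 The cost of $S^1$ is large

By (5), (6) and $mh\le2^{d/15}$, the following all hold with probability at least $0.99-o(1)$:

- $|Z|_1\le m$;
- every pair of independent principal sites has $\operatorname{dist}>d/20$;
- every principal site has $\operatorname{dist}>d/20$ from the zero coset.

Assume these events.

For EMD, suppose $|I_+|\ge h/2$; the other case is symmetric. Let $R$ be the union, over all $m$ copies, of the cosets indexed by $I_+$. Define
$$\Phi(x)=\max\Big\{0,\ r-\min_{y\in R}\|x-y\|_p\Big\}.$$
This function is 1-Lipschitz and takes values in $[0,r]$. It equals $r$ on $R$, and it vanishes at the origin and on all principal cosets indexed by $I_-$. Since $\sum_{i\in I_+}\sigma_i\ge h/2-2h/k$, testing against $\Phi$ gives
$$\operatorname{cost}(S^1)\ge r|C|\big(m(h/2-2h/k)-m\big)\ge r|C|mh/4\ge W/80.$$

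For MST and UFL, all principal sites are independent. Using also the minimum distance of $C$, their $mh|C|$ points are pairwise more than $r$ apart. So the open balls of radius $r/2$ around these points are disjoint. A spanning tree, drawn with straight segments, has length at least $r/2$ inside each ball. In UFL, each ball either contains a facility, which costs $r$, or its center pays at least $r/2$. Both costs are at least $mh|C|r/2\ge W/40$.

In all cases,
$$\Pr[\operatorname{cost}(S^1)\ge W/80]\ge0.99-o(1).\tag{10}$$

### 4.4 Conclusion

Our choice of $k$ gives $400c\epsilon<1/80$. By (9) and (10), comparing a $c$-approximation with $W/80$ identifies either case with probability at least $\frac23\cdot0.98>\frac58$.

Fix the protocol's coins so that its distinguishing advantage is at least $1/4$. Alice's message is now a function $M(u)$, and Bob's answer is a function of $(w,M(u))$. Proposition 5 therefore applies.

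For Theorem 1, it gives
$$s+1\ge\frac{2^{d/100}}{2\cdot10^5K^2h},$$
where $K,h$ depend only on $c,p$.

For Theorem 2, it gives
$$s+1\ge\frac{2^{d/(50k)}}{8\cdot10^5k^3}.$$
Since $k\le d\le2^{d/(400k)}$, the right side is at least $2^{d/(100k)}\,d/(8\cdot10^5)$. Hence $s\ge2^{d/(100k)}$ for large $d$. As $k=O_p(c^p)$, both theorems follow. ∎

## 5. Extensions and scope

**Distinct points.** Some formulations require distinct points in a grid $[\Delta]^d$. Number the copies of each $x$ from zero, and replace copy $i$ by $(x,i/4^d)$. In the dynamic stream, Bob deletes the lowest-numbered copies. No distance decreases, and none increases by more than 1.

For EMD, common copies still coincide, and every other point already paid at least 1. So EMD changes by a factor of at most 2. For MST and UFL, (10) is unaffected. The bound in (8) grows by at most the expected number of surviving points, which is at most $2W/d^{1/p}\le2\epsilon W$.

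After scaling and adjusting the constant in the choice of $k$, both theorems hold for distinct points in $\{0,\dots,4^d\}^{d+1}$.

**Real linear sketches.** The model of [3] counts real linear measurements of unlimited precision. Suppose $t$ measurements $c$-approximate $\|x\|_{\rm tr}$ with probability $3/4$ for every real zero-sum $x$, where $c\le d$. We may assume that the rows are orthonormal in the zero-sum subspace.

Alice sends the sketch of $1_A-n1_{\{0\}}$, rounded to precision $2^{-5d}$. This takes $O(td)$ bits. Bob subtracts his own sketch and adds independent $N(0,2^{-6d})$ noise to each coordinate. The result is within total variation $o(1)$ of the exact sketch of $1_A-1_B+\mathcal G$, where $\mathcal G$ is an isotropic Gaussian of that variance on the zero-sum subspace.

With probability $1-o(1)$ we have $\|\mathcal G\|_{\rm tr}\le2^{-d}$, whereas a nonzero EMD is at least 1. Bob outputs zero if the estimate is below $1/2$, and doubles it otherwise. This is a $4c$-approximation. So the EMD bounds hold for $t$ with a loss of a factor $O(d)$. In particular, $t=\Omega_{c,p}(2^{d/100}/d)$ for every constant $c$.

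**Scope.** The exponent $1/200$ is not optimized, and the constant in Theorem 1 deteriorates very rapidly with $c$. Our bounds concern one message or one pass, whereas the logarithmic bound of [2] also holds for interactive protocols. We do not resolve the multi-pass or planar versions of the EMD problem.

## References

1. A. Andoni, K. Do Ba, P. Indyk, D. Woodruff. Efficient sketches for Earth-Mover Distance, with applications. FOCS 2009.
2. A. Andoni, P. Indyk, R. Krauthgamer. Earth Mover Distance over high-dimensional spaces. SODA 2008.
3. A. Andoni, H. L. Nguyen, Y. Polyanskiy, Y. Wu. Tight lower bound for linear sketches of moments. ICALP 2013.
4. G. Arzhantseva, E. Guentner, J. Špakula. Coarse non-amenability and coarse embeddings. GAFA 22, 2012.
5. X. Chen, V. Cohen-Addad, R. Jayaram, A. Levi, E. Waingarten. Streaming Euclidean MST to a constant factor. STOC 2023; arXiv:2212.06546.
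6. X. Chen, R. Jayaram, A. Levi, E. Waingarten. New streaming algorithms for high dimensional EMD and MST. STOC 2022; arXiv:2111.03528.
7. A. Czumaj, A. Filtser, S. H.-C. Jiang, R. Krauthgamer, P. Veselý, M. Yang. Streaming facility location in high dimension via geometric hashing. arXiv:2204.02095.
8. J. Giliberti, M. Hajiaghayi. On Euclidean diameter in dynamic streams. arXiv:2611.33139.
9. K. Hosseini, S. Lovett, G. Yaroslavtsev. Optimality of linear sketching under modular updates. CCC 2019. (An earlier use of masking by a uniform group element, as in Section 4.1.)
10. P. Indyk. Algorithms for dynamic geometric problems over data streams. STOC 2004.
11. P. Indyk. Stable distributions, pseudorandom generators, embeddings, and data stream computation. J. ACM 53, 2006.
12. M. Kapralov, S. Mitrović, A. Norouzi-Fard, J. Tardos. Space efficient approximation to maximum matching size from uniform edge samples. SODA 2020; arXiv:1907.05725.
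13. S. Khot, A. Naor. Nonembeddability theorems via Fourier analysis. Math. Ann. 334, 2006.
14. M. Ostrovskii. Low-distortion embeddings of graphs with large girth. J. Funct. Anal. 262, 2012.
15. A. Padaki, K. Singal, E. Waingarten. A near-optimal space lower bound for Euclidean diameter estimation in dynamic streams. arXiv:2609.19089.
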